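# Optimal inapproximability of finite-valued CSPs in Choiceless Polynomial Time with rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dawar and Wang determined which finite-valued CSPs can be solved exactly in fixed-point logic with counting (FPC). We determine how well each of them can be approximated. FPC attains the threshold of the basic semidefinite relaxation, and even Choiceless Polynomial Time extended with rank operators cannot do better. No complexity assumption is used. In particular, we prove Tucker-Foltz's FPC Unique Games Conjecture, and its analogues for rank logic, Choiceless Polynomial Time, and their combination. We also show that the combined logic does not capture polynomial time.

## 1. Introduction

Let $\Gamma$ be a finite set of functions $D^r\to\mathbb Q\cap[0,1]$, of various arities, on a finite domain $D$. An instance $J$ applies functions from $\Gamma$ to tuples of variables, with nonnegative weights. Its value $\mathrm{val}(J)$ is the largest weighted average payoff of an assignment. Minimisation is covered by replacing $f$ with $1-f$.

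The *basic SDP* has a unit vector $u_0$, vectors $u_{x,a}$, and, for each constraint, a distribution on assignments to its variables. For $x,y$ in a constraint it requires $\langle u_{x,a},u_{y,b}\rangle=\Pr[x=a,y=b]$ and $\langle u_{x,a},u_0\rangle=\Pr[x=a]$. Its optimal average payoff is $\mathrm{sdp}(J)\ge \mathrm{val}(J)$.

The two principal extensions of FPC within polynomial time are rank logic, FPR [DGHL, GP], and Choiceless Polynomial Time with counting, CPT [BGS]. We write CPT+rk for their combination, defined in Section 2.

### Previous results

- Dawar and Wang [DW1] proved that the exact optimum for $\Gamma$ is either FPC-definable or undefinable even in infinitary counting logic. They also showed that FPC can approximate semidefinite programs [DW2].
- Atserias and Dawar [AD] proved optimal FPC-inapproximability for 3XOR and 3SAT.
- Tucker-Foltz [T1, T2] conjectured that FPC cannot separate unique games of value $1-\varepsilon$ from those of value $\delta$. He showed that this would make the basic SDP optimal within FPC. The best published gap I know is $(1/2,\delta)$, due to Dawar and Molnár [DM].
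- OpenAI [O] recently announced a proof of the Unique Games Conjecture. As an NP-hardness statement, it yields undefinability only if $\mathrm P\ne\mathrm{NP}$.
- Lichter [L] separated FPR from polynomial time; see also [DGL]. His query is definable in CPT, and his instances have no constant gap.
- I also recall a 2026 OpenAI announcement separating CPT from polynomial time by linear systems over $\mathbb F_3$. I have not been able to verify that reference, and I claim no priority for the separation of CPT alone. Rank operators solve such systems.

I know of no earlier unconditional constant-gap lower bound for FPR or CPT, and no earlier separation of CPT+rk from polynomial time.

### New results

**Theorem 1 (approximation dichotomy).** Fix $\Gamma$ and $0\le s<c\le1$.

(a) If some instance $J$ has $\mathrm{sdp}(J)>c$ and $\mathrm{val}(J)<s$, then no CPT+rk program separates instances of value $\ge c$ from those of value $\le s$.

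(b) Otherwise, for every $\varepsilon>0$, an FPC sentence separates instances of value $\ge c+\varepsilon$ from those of value $<s$.

**Theorem 2 (unique games).** For all $\varepsilon,\delta>0$ there is an alphabet $\mathbb F_2^\ell$ such that no CPT+rk program separates unique games of value $\ge1-\varepsilon$ from those of value $\le\delta$. This holds for unweighted games on simple bipartite graphs with translation constraints.

**Theorem 3.** CPT+rk does not capture polynomial time. Given a power of two $q$ and a system of linear equations modulo $q$ with six variables per equation, it cannot separate satisfiable systems from systems of value $\le3/4$.

The lower bounds also hold for non-uniform programs with no time bound, provided their intermediate structures have polynomial size. Theorem 1 does not decide boundary cases such as perfect completeness.

### Method and credit

The main new construction is in Section 3. It gives pairs of linear systems with three properties at once:

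1. Their values differ by an absolute constant.
2. A product of perfect groups acts on them. This forces every object of a polynomial-size choiceless computation to have a support whose size is bounded *independently of the modulus*.
3. Their local isomorphisms can be averaged consistently in every characteristic. In characteristic two this follows from a Chinese remainder theorem for perfect rings.

Support arguments go back to [BGS, DRR]. The idea of obtaining supports from a nonabelian central extension over a three-dimensional complex is one I recall from the CPT announcement above. The averaging plays the role of Lichter's blurers, and the use of perfect rings is suggested by descent for perfect schemes [BS]. The argument in other characteristics is in the spirit of [GP].

Section 5 reduces 3XOR to unique games. **That reduction, including its gadget and the strategy of its analysis, is due to OpenAI [O].** I have reconstructed it from recollection and the summary in [W], so details may differ. I prove it in full because we need it to be a logical interpretation, which NP-hardness does not give. No result from either OpenAI announcement is assumed.

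Notation in Sections 3 and 5 is local to those sections.

## 2. The model

All structures are finite and relational. Let $L^v$ be infinitary logic with $v$ variables and *rank quantifiers*. Such a quantifier binds disjoint tuples $\bar x,\bar y$ in a formula $\varphi$. It asserts that the 0/1 matrix defined by $\varphi$, with rows $\bar x$ and columns $\bar y$, has rank at least a given number over a given prime field. Counting is the special case of a diagonal matrix.

A *$v$-interpretation* $\Theta$ has finitely many tags, each with an arity, possibly zero. It uses $L^v$-formulas, one for each relevant combination of tags, to define

- a set of tagged tuples,
- an equivalence relation on this set, and
- relations invariant under the equivalence.

The structure $\Theta(A)$ is the quotient. The number of tags and the vocabulary are unrestricted.

**Definition.** For $v\ge2$, write $A\equiv_vB$ if $|A|=|B|=N\ge2$ and the following holds. Apply any finite sequence of $v$-interpretations to both structures, obtaining $A=A_0,\dots,A_n$ and $B=B_0,\dots,B_n$. If $\min(|A_i|,|B_i|)\le N^v$ for all $i$, then $A_n$ and $B_n$ satisfy the same $L^v$-sentences. In particular they have the same size.

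Two classes are *inseparable* if for every $v$ there are $A$ in the first and $B$ in the second with $A\equiv_vB$.

By [GKPS], CPT is equivalent to the following model. After an initial interpretation, iterate a fixed first-order interpretation with an equicardinality quantifier until a halting sentence holds. Then evaluate an output sentence. The number of steps and the sizes of the structures are polynomially bounded.

**CPT+rk** is this model with interpretations and sentences taken from FPR, where the characteristic may be given by a number term. It contains FPC, FPR and CPT.

On structures of a given size, an FPR step is simulated by two $v$-interpretations, with $v$ independent of that size. The first adjoins the number sort using tags of arity zero. The second unfolds the fixed points. So if a program accepts $A$, and $A\equiv_vB$ for $v$ large enough, then its run on $B$ has the same sizes, halts at the same step, and accepts. Thus **no CPT+rk program separates inseparable classes.**

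The following is immediate from the definition.

**Lemma 4.** Suppose $A\equiv_wB$, $\Theta$ is a $w$-interpretation, and $2\le|\Theta(A)|\le|A|^c$, where $c\ge1$ and $w\ge cv$. Then $\Theta(A)\equiv_v\Theta(B)$. In particular, a reduction given by a fixed interpretation transfers inseparability.

We represent an instance by a structure whose elements are its variables and its constraints. Unary predicates give the *type* of each constraint, such as its right-hand side or payoff function. Binary relations give its first variable, second variable, and so on. Constraints may be repeated, and so may variables within a constraint. Our hard instances have unit weights, and a first-order interpretation converts them to the format of [DW1].

A *local construction of arity $d$* transforms instances as follows.

- New variables are tagged tuples of at most $d$ old elements.
- New constraints are pairs consisting of a *seed*, from a fixed finite set, and a $d$-tuple of old constraints.
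- The seed and the types of these $d$ constraints determine the new type and the tags of its variables. They also determine which of the $d$ constraints, or which positions in their scopes, supply the entries of those variables.

A rational distribution on seeds is simulated by repeating seeds. A local construction is a quantifier-free $2d$-interpretation, regardless of the numbers of types, tags and seeds. Its output has size $O(N^d)$.

## 3. Indistinguishable linear systems

**Theorem 5.** For every $v\ge2$ there is a power of two $q$ for which there are arbitrarily large systems $A\equiv_vB$ of equations
$$x_1+x_2+x_3-x_4-x_5-x_6=a\pmod q$$
with $\mathrm{val}(A)=1$ and $\mathrm{val}(B)\le3/4$.

### 3.1 A locally acyclic complex

Put $s=26v$. By the Erdős–Sachs theorem there is a finite simple 140-regular graph $G$ of girth greater than $4vs$. Orient its edges, and let $X=G\times G\times G$ be the product cubical complex. Its cells are triples whose entries are vertices or edges of $G$. We call 2-cells *squares* and 3-cells *cubes*. Write $C^i(X;R)$ for cochains with values in an abelian group $R$, $\delta$ for the coboundary, and $[c:f]=\pm1$ for incidence signs.

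A *forest* is an acyclic set of edges of $G$. Every set of at most $4vs$ edges is a forest. For a forest $F$, let $X_F$ consist of the cells all of whose edge entries lie in $F$. It is a disjoint union of products of three trees. Hence
$$H^i(X_F;R)=0\quad(i\ge1),\qquad X_F\cap X_{F'}=X_{F\cap F'}.$$

Given $\beta\in C^3(X;R)$, define
$$\mathrm{Sol}(F)=\{\sigma\in C^2(X_F;R):\delta\sigma=\beta\text{ on }X_F\},$$
$$K_F=\{k\in C^1(X;R):\delta k=0\text{ on }X_F\}.$$

**Lemma 6.** Let $F,F'$ be forests.

(a) $\mathrm{Sol}(F)$ is nonempty, and any two of its elements differ by the restriction of some $\delta k$.

(b) If $F'\subseteq F$, every element of $\mathrm{Sol}(F')$ extends to an element of $\mathrm{Sol}(F)$. Two extensions differ by $\delta k$ with $k\in K_{F'}$.

(c) $K_F+K_{F'}=K_{F\cap F'}$.

*Proof.* Part (a) is the vanishing of $H^3$ and $H^2$, with 1-cochains extended by zero.

For (b), take any element of $\mathrm{Sol}(F)$ and correct it by a coboundary, using (a) for $F'$. The second assertion follows from (a) for $F$.

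For (c), let $k\in K_{F\cap F'}$. Since $H^1$ vanishes, some $k-\delta g$ is zero on $X_{F\cap F'}$. It is therefore the sum of a cochain vanishing on $X_F$ and one vanishing on $X_{F'}$. Also $\delta g\in K_F$. The reverse inclusion is clear. ∎

**Lemma 7.** There is a $\{0,1\}$-valued 3-cochain $b$ such that, for every $y\in C^2(X;\mathbb R/\mathbb Z)$, the equation $\delta y=b/2$ holds on at most $3/4$ of the cubes.

*Proof.* If there are $n$ cubes, there are $3n/70$ squares. Round the values of $y$ to multiples of $1/16$. Each value of $\delta y$ changes by at most $6/32<1/4$. So the rounded cochain determines a 0/1 vector that agrees with $b$ wherever $\delta y=b/2$.

There are at most $16^{3n/70}$ such vectors. A random $b$ agrees with a given one on more than $3n/4$ cubes with probability at most $e^{-n/8}$. Since $(3/70)\ln16<1/8$, a union bound finishes the proof. ∎

Fix this $b$. A family of functions $\mu_F:\mathrm{Sol}(F)\to\mathbb F_2$ is *consistent* if each has finite support and total sum 1, and $\mu_{F'}$ is the push-forward of $\mu_F$ under restriction whenever $F'\subseteq F$.

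**Lemma 8.** For some power of two $q$, the system with $R=\mathbb Z_q$ and $\beta=(q/2)b$ has a consistent family indexed by all forests.

*Proof.* We first construct a family for $R=\mathbb Z[1/2]$ and $\beta=b$, by induction on $|F|$. The set $\mathrm{Sol}(\emptyset)$ is a single point, to which we give mass 1.

Let $F\neq\emptyset$ have maximal proper subsets $F_1,\dots,F_n$. Subtract a fixed element of $\mathrm{Sol}(F)$. For every $F'\subseteq F$, this identifies $\mathrm{Sol}(F')$ with the group $Z_{F'}$ of 2-cocycles on $X_{F'}$, compatibly with restriction. Finitely supported functions become elements of the group algebra $\mathbb F_2[Z_{F'}]$. Doubling is bijective on $Z_{F'}$, so *squaring is an automorphism of this algebra*.

Let $I_{F'}$ be the kernel of the surjection $\mathbb F_2[Z_F]\to\mathbb F_2[Z_{F'}]$. It is closed under square roots, because squaring is injective on the quotient. It is generated by the elements $[\delta k]-1$ with $k\in K_{F'}$. Writing $I_i=I_{F_i}$, Lemma 6(c) gives
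$$I_i+I_j=I_{F_i\cap F_j}.$$
Choose lifts $r_i\in\mathbb F_2[Z_F]$ of $\mu_{F_i}$. By the induction hypothesis, $r_i-r_j\in I_i+I_j$.

We need $r$ with $r\equiv r_i\pmod{I_i}$ for all $i$. Start with $r=r_1$, and suppose the congruences hold for $i<j$. Then $x=r-r_j$ belongs to $I_i+I_j$ for every $i<j$. Multiplying these memberships gives
$$x^{2^j}\in\Big(\bigcap_{i<j}I_i\Big)+I_j.$$
Taking square roots $j$ times gives $x=u+u'$ with $u\in\bigcap_{i<j}I_i$ and $u'\in I_j$. Now $r-u$ satisfies the congruences for all $i\le j$. The final $r$ is the required $\mu_F$.

There are finitely many forests, and all the $\mu_F$ have finite support. So some $2^t$ clears all denominators in these supports. Put $q=2^{t+1}$ and push the family forward along $\sigma\mapsto2^t\sigma\bmod q$. This map commutes with restriction and produces solutions for $\beta=2^tb$. ∎

From now on $R=\mathbb Z_q$, $\beta=(q/2)b$, and $K=C^1(X;\mathbb Z_q)$.

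### 3.2 The systems and their symmetries

Let $m\ge5$ be a large multiple of $q$. For $\gamma\in\{0,\beta\}$, define a system $I(\gamma)$ as follows.

- Its variables are triples $(f,\iota,t)$. Here $f$ is a square, $\iota$ maps the four 1-cells of $f$ to $[m]$, and $t\in\mathbb Z_q$.
- Its equations are triples $(c,\iota,(t_f)_f)$. Here $c$ is a cube, $\iota$ maps its twelve 1-cells to $[m]$, and $t_f\in\mathbb Z_q$ for each of its six squares. The equation is
$$\sum_f[c:f]\,x_{(f,\iota|f,t_f)}=\sum_f[c:f]\,t_f-\gamma(c).$$

The squares of each cube are listed in a fixed order, with the three positive signs first. Both systems have the same size $N$, and $N\le m^{13}$ for large $m$.

**Lemma 9.** $\mathrm{val}(I(0))=1$ and $\mathrm{val}(I(\beta))\le3/4$.

*Proof.* The assignment $x_{(f,\iota,t)}=t$ satisfies $I(0)$.

Given an assignment $x$ for $I(\beta)$, choose uniformly a map $\iota$ from all 1-cells to $[m]$ and a cochain $t\in C^2(X;\mathbb Z_q)$. These select a uniformly random equation over each cube. Put $y(f)=t(f)-x_{(f,\iota|f,t(f))}$. The equation selected over $c$ holds exactly when $\delta y(c)=\beta(c)$. Apply Lemma 7 to $y/q$ and average. ∎

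Let $P$ be the group of permutations of $[m]\times\mathbb Z_q$ of the form
$$(i,t)\mapsto(\rho(i),t+z_i),\qquad \rho\in\mathrm{Alt}(m),\quad\sum_iz_i=0.$$
Let $H$ be a direct product of copies of $P$, one for each 1-cell $e$. The element $(\rho_e,z_e)_e$ acts on variables by
$$(f,\iota,t)\mapsto\Big(f,\ (\rho_e(\iota_e))_e,\ t+\sum_e[f:e]\,z_{e,\iota_e}\Big),$$
and correspondingly on equations. Since $\delta\delta=0$, it preserves right-hand sides. So $H$ acts by automorphisms on both systems.

As $q$ divides $m$, the constant vectors $z$ have sum zero. They embed $K$ in $H$, and $k\in K$ acts by $t\mapsto t+\delta k(f)$.

**Lemma 10.** If $H$ acts on a set of size at most $m^a$, then each point is fixed by all but at most $2a$ of the direct factors of $H$.

*Proof.* The normal closure of $\mathrm{Alt}(m)$ in $P$ contains $z-\rho z$ for every vector $z$ of sum zero. Taking $z=e_1-e_3$ and $\rho=(12)(45)$ gives $e_1-e_2$. Its conjugates generate all vectors of sum zero, so the normal closure is $P$.

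It follows that $P$ is perfect. It also follows that every proper subgroup of $P$ has index at least $m$, because the simple group $\mathrm{Alt}(m)$ acts trivially on any set of fewer than $m$ points.

Let $H'$ be a point stabiliser, and order the factors. Let $P_i$ be the group of $i$-th coordinates of those elements of $H'$ that are trivial in all later coordinates. Define $P_i'$ likewise, using earlier coordinates. Then
$$|H'|=\prod_i|P_i|=\prod_i|P_i'|.$$
Since $[H:H']\le m^a$, we have $P_i=P_i'=P$ for all but at most $2a$ indices. For such an index, the commutator of an element of the first kind with one of the second is trivial outside coordinate $i$. These commutators generate the whole factor $[P,P]=P$. ∎

### 3.3 Twisted pairs

Let $H$ act by automorphisms on a structure $A$. For a forest $F$, let $A_F$ be the possibly empty substructure of elements fixed by $K_F$. It is $K$-invariant, since $K$ is abelian. Say that $A$ has *width at most $w$* if every element lies in some $A_F$ with $|F|\le w$.

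In that case Lemma 6(c) shows that each element $a$ has a least forest $\mathrm{supp}(a)$ with $a\in A_{\mathrm{supp}(a)}$. It depends only on the stabiliser of $a$ in $K$, so it is constant on $K$-orbits. The support of a tuple is the union of the supports of its entries.

**Lemma 11.** If $A$ has width at most $w$ for some $w$, and $|A|\le m^{s/2}$, then $A$ has width at most $s$.

*Proof.* By Lemma 10, an element $a$ is fixed by all factors outside a set $T$ of at most $s$ 1-cells. Each 1-cell has exactly one edge entry, so $T\subseteq X_F$ for a forest $F$ with $|F|\le s$.

Let $k\in K_F$. Since $H^1(X_F)=0$, some $k-\delta g$ vanishes on $X_F$, and hence fixes $a$. The cochain $\delta g$ lies in every $K_{F'}$, so it acts trivially on $A$. Thus $k$ fixes $a$. ∎

A *twisted pair of width at most $w$* consists of two such structures $A,B$ of width at most $w$, together with isomorphisms
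$$\pi_\sigma:A_F\to B_F\qquad(F\text{ a forest},\ \sigma\in\mathrm{Sol}(F))$$
satisfying:

- **(T1)** If $\tau$ extends $\sigma$, then $\pi_\tau$ extends $\pi_\sigma$.
- **(T2)** $\pi_{\sigma+\delta k}(a)=\pi_\sigma(ka)=k\pi_\sigma(a)$ for all $k\in K$.

By (T2), these maps preserve supports.

The systems $I(0),I(\beta)$ form a twisted pair of width at most 3. Indeed, the elements fixed by $K_F$ are exactly those over cells of $X_F$. Any other square or cube has a 1-cell outside $X_F$, whose indicator belongs to $K_F$ and moves the elements over that square or cube. Let $\pi_\sigma$ add $\sigma(f)$ to each $t$-coordinate over $f$. It preserves right-hand sides because $\delta\sigma=\beta$ on $X_F$, and (T1) and (T2) are clear.

**Lemma 12.** Let $(A,B)$ be a twisted pair of width at most $s$. For every $\varphi\in L^v$, every $\sigma\in\mathrm{Sol}(F)$, and every assignment $\bar a$ in $A_F$ to the free variables,
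$$A\models\varphi(\bar a)\iff B\models\varphi(\pi_\sigma\bar a).$$

*Proof.* We use induction on $\varphi$. By (T1) we may assume $F=\mathrm{supp}(\bar a)$. All the edge sets below have size at most $4vs$, so they are forests.

Atomic formulas and Boolean connectives are immediate. For an existential quantifier, in either direction, extend $\sigma$ to include the support of a witness.

Now consider a rank quantifier. Let $M,M'$ be the matrices defined in $A,B$. Both are invariant under $K_F$. For a $K_F$-orbit $O$ of row or column tuples in $A$, put $F_O=F\cup\mathrm{supp}(O)$.

Choose $\tau\in\mathrm{Sol}(F_O)$ extending $\sigma$. Then $O'=\pi_\tau(O)$ is a $K_F$-orbit in $B$. It does not depend on $\tau$, by Lemma 6(b) and (T2). The inverse maps show that $O\mapsto O'$ is a size-preserving bijection between the sets of orbits.

Regard $\pi_\tau$ as a linear map between the spaces with bases $O$ and $O'$. The induction hypothesis gives the block identity
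$$M'_{O_1',O_2'}\,\pi_\tau=\pi_\tau\,M_{O_1,O_2}\tag{1}$$
whenever $\tau$ extends $\sigma$ to a forest containing $F_{O_1}\cup F_{O_2}$. It suffices to find invertible maps $S_O$, one for each orbit, such that
$$M'_{O_1',O_2'}\,S_{O_2}=S_{O_1}\,M_{O_1,O_2}\tag{2}$$
for all $O_1,O_2$. Their direct sums then show that $M$ and $M'$ have equal rank.

*Characteristic two.* Take the family from Lemma 8. Some $\sigma_1$ has $\mu_F(\sigma_1)=1$. Translate the whole family by a coboundary carrying $\sigma_1$ to $\sigma$, and discard all solutions that do not extend $\sigma$. This gives a consistent family $\mu'$ on the forests containing $F$, supported on extensions of $\sigma$. Put
$$S_O=\sum_\tau\mu'_{F_O}(\tau)\,\pi_\tau|_O.$$
Summing (1) with weights $\mu'_{F_{O_1}\cup F_{O_2}}$ gives (2), by consistency and (T1).

To see that $S_O$ is invertible, fix one extension $\tau_0$ and write the others as $\tau_0+\delta k_\tau$ with $k_\tau\in K_F$. Then $S_O=\pi_{\tau_0}\circ u$, where $u=\sum_\tau\mu'_{F_O}(\tau)[k_\tau]\in\mathbb F_2[K_F]$. The group $K_F$ is abelian of exponent dividing $q$, a power of two. Hence $u^q=\sum_\tau\mu'_{F_O}(\tau)=1$.

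*Other characteristics.* Pass to an algebraic closure, which preserves ranks. Since $K_F$ is an abelian 2-group, each orbit space is a direct sum of eigenspaces for characters $\chi$ of $K_F$. The blocks of $M$ and $M'$, and the maps $\pi_\tau$, respect this decomposition.

For each character $\chi$ that occurs, choose one orbit $O_\chi$ in which it occurs, and put $F_\chi=F_{O_\chi}$. Then $\chi$ is trivial on $K_{F_\chi}$. Fix an extension $\tau_\chi\in\mathrm{Sol}(F_\chi)$ of $\sigma$.

On the $\chi$-eigenspace of any orbit $O$, define $S_O$ to be $\pi_\tau$, where $\tau$ extends $\tau_\chi$ to $F_\chi\cup F_O$. Two choices of $\tau$ differ by $\delta k$ with $k\in K_{F_\chi}$, and $k$ acts on this eigenspace as $\chi(k)=1$. So $S_O$ is well defined. It maps each eigenspace isomorphically onto the corresponding one for $O'$. Finally, (2) holds on each $\chi$-eigenspace by (1), applied to an extension of $\tau_\chi$ to $F_\chi\cup F_{O_1}\cup F_{O_2}$. ∎

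**Lemma 13.** Let $(A,B)$ be a twisted pair of width at most $s$, and let $\Theta$ be a $v$-interpretation. Then $(\Theta(A),\Theta(B))$ is a twisted pair of width at most $vs$, and its two structures have equal size.

*Proof.* The action of $H$ passes to both interpreted structures, fixing tags. We suppress tags from the notation. An element $x=[\bar a]$ is fixed by $K_{\mathrm{supp}(\bar a)}$. This gives the width bound and shows that $\mathrm{supp}(x)\subseteq\mathrm{supp}(\bar a)$.

For $F\supseteq\mathrm{supp}(x)$ and $\sigma\in\mathrm{Sol}(F)$, define
$$\pi'_\sigma(x)=[\pi_\tau\bar a].$$
Here $\tau$ is any solution on a forest containing $\mathrm{supp}(\bar a)$ that agrees with $\sigma$ on $X_{\mathrm{supp}(x)}$. By Lemma 12, the right side is an element of $\Theta(B)$.

Suppose $(\bar a_1,\tau_1)$ and $(\bar a_2,\tau_2)$ are two choices. Restrict $\tau_i$ to $\mathrm{supp}(\bar a_i)$, and then extend both to the union of the two supports. Now $\tau_2=\tau_1+\delta k$ with $k\in K_{\mathrm{supp}(x)}$. Hence $[k\bar a_2]=x=[\bar a_1]$, and Lemma 12 gives
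$$[\pi_{\tau_2}\bar a_2]=[\pi_{\tau_1}k\bar a_2]=[\pi_{\tau_1}\bar a_1].$$
So $\pi'_\sigma$ is well defined.

Properties (T1) and (T2) follow directly from the definition. By (T2), $\mathrm{supp}(\pi'_\sigma x)\subseteq\mathrm{supp}(x)$. The same construction with the maps $\pi_\tau^{-1}$ therefore gives an inverse $\Theta(B)_F\to\Theta(A)_F$.

To check a relation on $x_1,\dots,x_n$, choose representatives $\bar a_i$. They have at most $v$ entries in total. Restrict $\sigma$ to $\bigcup_i\mathrm{supp}(x_i)$, extend it to a single $\tau$ on $\bigcup_i\mathrm{supp}(\bar a_i)$, and apply Lemma 12. Thus $\pi'_\sigma$ is an isomorphism.

The orbit correspondence from the proof of Lemma 12, taken with $F=\emptyset$ and single elements, shows that the sizes agree. ∎

*Proof of Theorem 5.* Start with $A_0=I(0)$ and $B_0=I(\beta)$, whose values are given by Lemma 9. Consider a sequence of interpretations as in the definition of $\equiv_v$.

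If $(A_i,B_i)$ is twisted of width at most $s$, then $(A_{i+1},B_{i+1})$ is twisted by Lemma 13. Both new structures have size at most $N^v\le m^{13v}=m^{s/2}$. So Lemma 11 brings their width back down to $s$.

By induction the last pair has width at most $s$. Lemma 12 with $F=\emptyset$ shows that its members satisfy the same sentences. Finally, $m$ was chosen after $q$ and can be arbitrarily large. ∎

*Proof of Theorem 3.* To use one vocabulary for all $q$, adjoin an ordered copy of $\mathbb Z_q$ and record right-hand sides by a binary relation. This is a 2-interpretation with output size $N+q\le N^2$. Lemma 4 and Theorem 5 give inseparability. Solvability of linear equations modulo $q$ is decidable in polynomial time, for example by Smith normal form. ∎

## 4. From modulus $q$ to 3XOR

In a *projection game*, two provers receive correlated questions. Given both questions, each answer of the first prover determines the one accepted answer of the second. We use two published results.

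**Parallel repetition [Rao].** For every $\gamma>0$ there is $\omega<1$ such that, if a projection game has value at most $1-\gamma$, its $u$-fold repetition has value at most $\omega^u$. The constant does not depend on the answer sets.

**Håstad's test [H, §5].** Given a projection game and $0<\xi<1/2$, introduce a bit $x_{Q,g}$ for each question $Q$ and each Boolean function $g$ on its answers. Impose $x_{Q,g+1}=x_{Q,g}+1$ by storing only one bit of each pair. Choose questions $Q,Q'$ with projection $\pi$, uniform functions $f,g$, and a function $\nu$ whose values are independently 1 with probability $\xi$. Output the equation
$$x_{Q',f}+x_{Q,g}+x_{Q,g+f\circ\pi+\nu}=0.$$
If the game has value 1, this 3XOR system has value at least $1-\xi$. If the system has value at least $(1+\delta)/2$, where $\delta>0$, the game has value at least $4\xi\delta^2$.

The *equation–variable game* of a linear system gives a random equation to the first prover, who answers with a tuple satisfying it. The second prover receives the variable in a random position and must give the same value for it. If the system has $w$ positions per equation and value at most $3/4$, the game has value at most $1-1/(4w)$.

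**Theorem 14.** For every $\xi>0$, the 3XOR systems of value $\ge1-\xi$ are inseparable from those of value $\le1/2+\xi$.

*Proof.* We may assume that $\xi<1/2$ is rational. Take $\omega$ for $\gamma=1/24$, and choose $u$ with $\omega^u<16\xi^3$. Apply Håstad's test to the $u$-fold repeated equation–variable games of the systems in Theorem 5. The outputs have the required values.

Identify the solutions of each equation with $\mathbb Z_q^5$ through their first five entries. The projections then depend only on the chosen positions and the right-hand sides. So this is a local construction of arity $u$, with the positions and $f,g,\nu$ as its seed.

The number of seeds depends on $q$, but $u$ does not. For fixed $q$ and large $N$, the output has size at most $N^{u+1}$. Given $v$, apply Theorem 5 with parameter $(u+1)v\ge2u$, take $N$ large, and use Lemma 4. ∎

## 5. A local reduction to unique games

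This section follows the approach of [O], as explained in the introduction. Vector spaces are finite and over $\mathbb F_2$ unless stated otherwise.

### 5.1 The gadget

A *$\Sigma$-gadget* consists of a space $V\supseteq\Sigma$, a rational distribution $\nu$ on $V$, and a map $C:V\to\Sigma$ with
$$C(x+c)=C(x)+c\qquad(c\in\Sigma).$$
Its *change* is $C(x+a)-C(x)$, for uniform $x$ and independent $a\sim\nu$. Its *error* is the probability that the change is nonzero. Translating $x$ by $\Sigma$ shows that $C(x)$ is uniform and independent of the change.

For a subspace $S\le\Sigma^*$, let $\mathrm{vis}(S)$ be the minimum of $\Pr_{a\sim\nu}[a\notin Z^\perp]$ over subspaces $Z\le V^*$ whose restriction to $\Sigma$ contains $S$. It is monotone in $S$.

**Lemma 15.** For every $\varepsilon>0$ there is $r$ such that every $\Sigma$ has a gadget of error at most $\varepsilon$ with $\mathrm{vis}(S)\ge1/8$ whenever $\dim S\ge r$.

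*Proof.* **Sums.** Suppose we have a $B$-gadget and linear maps $J_i:B\to Y$, for $i\in I$, whose images span $Y$. Put
$$V'=V^I\Big/\Big\{b\in B^I:\sum_i J_ib_i=0\Big\},\qquad C'(x)=\sum_iJ_iC(x_i).$$
Identify the image of $B^I$ with $Y$. Let $\nu'$ place a sample from $\nu$ in a uniformly random coordinate. This is a $Y$-gadget. Its change is $J_i\Delta$, where $i$ is uniform and $\Delta$ is an independent copy of the old change. Restricting functionals to each coordinate gives
$$\mathrm{vis}'(S)\ge\mathbb E_i\,\mathrm{vis}(J_i^*S).\tag{3}$$

**A quadratic step.** Let $\mathbb F$ be a field of characteristic two and order $w$. Put
$$B=\mathbb F^3,\qquad Q(x)=(x_2x_3,x_1x_3,x_1x_2),\qquad\theta=\frac1{w^2+w+1}.$$
Then $Q(x+a)=Q(x)+Q(a)+a\times x$, where $\times$ is the cross product. For each of the $1/\theta$ one-dimensional $\mathbb F$-subspaces $A\le B$, define
$$U_A=\{(a,Q(a)+u):a\in A,\ u\in A^\perp\}.$$
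Here $A^\perp$ is taken for the dot product. Each $U_A$ is an $\mathbb F_2$-subspace of size $|B|$, and together they span $B\times B$.

Given a $B$-gadget, form the sum over all pairs $(A,J)$, where $J:B\to U_A$ is an $\mathbb F_2$-isomorphism. Compose its output with $(x,y)\mapsto y+Q(x)$. Identifying $B$ with $0\times B$, we obtain a new $B$-gadget.

If the old change is zero, so is the new one. Otherwise, given $A$, the sum changes by a uniform nonzero $(a,Q(a)+u)\in U_A$. The new change is $u+a\times x$, with $x$ uniform and independent. It is nonzero if $a=0$, and uniform on $A^\perp$ if $a\ne0$. So it vanishes with probability
$$\frac{w^3-w^2}{w^3-1}\,w^{-2}=\theta.$$
Thus the step multiplies the error by $1-\theta$.

Identify $B^*$ with $B$ through the pairing $\mathrm{Tr}(z\cdot y)$. A space of functionals on $B\times B$ whose restriction to $0\times B$ contains $S$ must contain $S_g=\{(g(z),z):z\in S\}$, for some $\mathbb F_2$-linear $g:S\to B$.

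Suppose $z\ne0$ and the functional $(g(z),z)$ vanishes on $U_A$. Vanishing on $0\times A^\perp$ forces $A=\mathbb Fz$. Vanishing on $(tz,t^2Q(z))$ for all $t\in\mathbb F$, together with $\mathrm{Tr}(y)=\mathrm{Tr}(y^2)$, then forces
$$(g(z)\cdot z)^2=z\cdot Q(z)=z_1z_2z_3.\tag{4}$$
Let $\mathrm{bad}(S)$ be the maximum over $g$ of the number of nonzero $z\in S$ satisfying (4). Let $t_A$ be the dimension of the subspace of $S_g$ vanishing on $U_A$. We have shown that
$$\sum_A(2^{t_A}-1)\le\mathrm{bad}(S).\tag{5}$$

**Few bad vectors.** We claim that, for fixed $j\ge1$ and large $w$, a uniformly random $j$-dimensional $S$ has $\mathbb E\,\mathrm{bad}(S)\le4j$.

For $c\in\mathbb F_2^j$, put $X_c=\sum_i c_iX_i$, and define $Y_c,Z_c$ likewise, using $3j$ indeterminates in all. Fix a set $T$ of $3j+1$ nonzero vectors $c$. Over the rational function field in these indeterminates, let $W$ be the span of the $3j$ functions $c_iX_c$, $c_iY_c$, $c_iZ_c$ on $T$. It is a proper subspace of the functions on $T$, and it lies in the span of the monomials $c_ic_k$.

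Some monomial $c_ic_kc_l$, with repeated indices allowed, lies outside $W$. Otherwise $W$ would contain each $c_i$ and be closed under multiplication by each $c_i$. It would then contain all nonconstant monomials, which span all functions on $T$.

Hence there is a vector of polynomials $(p_c)_{c\in T}$ orthogonal to $W$ but not to every $c_ic_kc_l$. The polynomial
$$D_T=\sum_cp_c^2X_cY_cZ_c=\sum_{i,k,l}\Big(\sum_cp_cc_ic_kc_l\Big)^2X_iY_kZ_l$$
is nonzero, since different triples $(i,k,l)$ give different parity patterns of exponents.

Substitute independent uniform elements of $\mathbb F$ for the indeterminates. With probability $1-O_j(1/w)$, every $D_T$ is nonzero and the map $c\mapsto z(c)=(X_c,Y_c,Z_c)$ is injective. Given injectivity, its image $S$ is uniform.

If (4) held at $z(c)$ for all $c\in T$, then
$$D_T=\Big(\sum_cp_c\,g(z(c))\cdot z(c)\Big)^2.$$
This is zero, because $g(z(c))$ is linear in $c$ and $p$ is orthogonal to the functions spanning $W$. So $\mathrm{bad}(S)\le3j$ with probability $1-O_j(1/w)$. Always $\mathrm{bad}(S)<2^j$, and the claim follows.

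**Iteration.** Let $h_j=\sum_{i=1}^j1/i$. Choose a positive integer $\lambda$ with $e^{-\lambda}\le\varepsilon$, then $r_0$ with $h_{r_0}\ge8\lambda$. Choose $w$ so large that $\dim_{\mathbb F_2} B\ge r_0$ and the claim holds for all $j\le r_0$.

Start with $V=B$, $C=\mathrm{id}$ and uniform $\nu$. After $n$ quadratic steps, let $\phi_n(j)$ be the average of $\mathrm{vis}$ over $j$-dimensional subspaces. We show that
$$\phi_n(j)\ge\frac{h_j-4n\theta}{2h_{r_0}}\qquad(0\le j\le r_0).\tag{6}$$
This is clear for $j=0$. It holds for $n=0$ because then $\mathrm{vis}(S)\ge1/2$ for $S\neq0$.

For the inductive step, fix $S$ and a map $g$ arising from a minimising $Z$. For fixed $A$ and random $J$, the space $J^*S_g$ is uniform of dimension $j-t_A$. By (3), the new value of $\mathrm{vis}(S)$ is at least $\mathbb E_A\phi_n(j-t_A)$. Moreover,
$$h_j-h_{j-t}=\sum_{u=0}^{t-1}\frac1{j-u}\le\sum_{u=0}^{t-1}\frac{u+1}j\le\frac{2^t-1}j.$$
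By (5) and the claim, $\mathbb E_{S,A}(h_j-h_{j-t_A})\le4\theta$. This proves (6).

Take $n=\lambda/\theta$. The error is at most $(1-\theta)^n\le\varepsilon$, and $\mathrm{vis}(B^*)\ge\phi_n(r_0)\ge1/4$.

Finally, form the sum over all linear maps $J:B\to\Sigma$. This does not increase the error. If $\dim S\ge r:=\dim_{\mathbb F_2} B+1$, then $J^*S=B^*$ with probability at least $1-|B|/|S|\ge1/2$. Now (3) gives $\mathrm{vis}(S)\ge1/8$. ∎

### 5.2 The test

We use the expansion theorem of Khot, Minzer and Safra [KMS], in the matrix form proved by Ellis, Kindler and Lifshitz [EKL, small-set expansion theorem for the shortcode graph].

**Expansion theorem.** For every $\eta>0$ there are $d$ and $\alpha>0$ with the following property. Let $|\Sigma|,|L|\ge4/\eta$, and let $\mathcal S\subseteq\Sigma\otimes L$ be nonempty. Suppose
$$\Pr_{M\in\mathcal S,\ a\in\Sigma,\ l\in L}[M+a\otimes l\in\mathcal S]\ge\eta.$$
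Then $\mathcal S$ has density at least $\alpha$ in a coset of some $\Sigma_0\otimes L_0$, where $\Sigma_0\le\Sigma$ and $L_0\le L$ have codimension at most $d$.

(The statement in [EKL] uses a uniform rank-one matrix. Our $a\otimes l$ is zero with probability at most $\eta/2$, and is otherwise uniform of rank one.)

Fix a 3XOR system, a $\Sigma$-gadget and an integer $k$. For an equation $e$, let $S_e\subseteq\mathbb F_2^3$ be the affine plane of triples whose sum is its right-hand side.

A *question* $O$ is a $k$-tuple whose entries are equations, variables or blanks. Its answer space $S_O$ is the product of the corresponding planes $S_e$, copies of $\mathbb F_2$, and single points. Let $L_O$ be the space of affine functions $S_O\to\mathbb F_2$. A *query* is a pair $(O,P)$, where $P\in V\otimes L_O$ is an affine map $S_O\to V$.

To *reduce* a query, replace by a blank each entry on which $P$ does not depend. If the linear part of $P$ in an equation entry has rank one, it factors through exactly one of the three positions. Replace that equation by the variable in that position. Regard $P$ as a map on the smaller answer space.

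A *table* $T$ assigns elements of $\Sigma$ to reduced queries, subject to $T(O,P+c)=T(O,P)+c$ for constants $c\in\Sigma$. Write $T_O(P)$ for its value on the reduction of $(O,P)$.

The test on two tables $T,T'$ chooses a uniform $k$-tuple $U$ of equations, uniform $P\in V\otimes L_U$ and $l\in L_U$, and $a\sim\nu$. It accepts if
$$T_U(P)=T'_U(P+a\otimes l).$$

**Proposition 16.** For every $\varepsilon>0$, one can choose $\Sigma$, the gadget and $k$ so that, for every 3XOR system:

(a) if its value is at least $1-\xi$, some tables pass with probability at least $1-\varepsilon-k\xi$;

(b) if its value is at most $3/4$, all tables pass with probability less than $15/16$.

*Proof.* Take $r$ from Lemma 15 and put $\eta=2^{-r}/3$. Take $d,\alpha$ from the expansion theorem. Choose $\Sigma$ with $|\Sigma|\ge\max(4/\eta,2^{d+1}/\alpha)$, and take its gadget from Lemma 15. The large integer $k$ is chosen last.

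For (a), a good assignment gives a point $x_O\in S_O$ for each question, with arbitrary choices at violated equations. Let both tables be $(O,P)\mapsto C(P(x_O))$. With probability at least $1-k\xi$, all equations of $U$ are satisfied. The test then compares $C(P(x_U))$ with $C(P(x_U)+l(x_U)a)$. Since $P(x_U)$ is uniform, these differ with probability at most $\varepsilon$.

For (b), suppose the system has value at most $3/4$ and the test accepts with probability at least $15/16$.

**Step 1: changing the noise.** Characters of $V\otimes L_U$ correspond to linear maps $\Phi:L_U\to V^*$. Averaging over the perturbation $a\otimes l$ has eigenvalue $\Pr_a[a\in(\mathrm{im}\,\Phi)^\perp]\ge0$. The operator is therefore positive semidefinite, so one of $(T,T)$ and $(T',T')$ passes with probability at least $15/16$. Assume it is $(T,T)$.

Let $f_{U,y}$ be the indicator of $T_U=y$. The squared Fourier coefficients of these functions, summed over $y$ and averaged over $U$, have total mass 1. Let $j(\Phi)$ be the dimension of the restriction of $\mathrm{im}\,\Phi$ to $\Sigma$. The eigenvalue is at most $7/8$ when $j(\Phi)\ge r$. So at least half of the mass has $j(\Phi)<r$.

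If $a$ is instead uniform in $\Sigma$, the eigenvalue is $2^{-j(\Phi)}$. Consequently
$$\Pr_{U,P,l,\ a\in\Sigma}[T_U(P)=T_U(P+a\otimes l)]\ge2^{-r}=3\eta.\tag{7}$$

**Step 2: many good cosets.** Let $\Sigma_0\le\Sigma$ have codimension at most $d$. Call a coset of $\Sigma_0\otimes L_U$ in $V\otimes L_U$ *good* if it contains a coset of some $\Sigma_0\otimes L_0$, with $\operatorname{codim}L_0\le d$, on which some $f_{U,y}$ has mean at least $\alpha$.

At least an $\eta$ fraction of pairs $(U,P)$ lie in a good coset for some $\Sigma_0$. Suppose not. Partition the remaining pairs according to $U$, the coset $P+\Sigma\otimes L_U$, and the value $T_U(P)$. By (7), the two queries lie in a common part with probability at least $\eta$. So some nonempty part satisfies the hypothesis of the expansion theorem. It then meets a good coset, which is a contradiction.

We can therefore fix one $\Sigma_0$ for which $P+\Sigma_0\otimes L_U$ is good with probability at least $\eta_1$. Here $\eta_1$ is $\eta$ divided by the number of subspaces of $\Sigma$.

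**Step 3: extracting an answer.** Let $\mathcal C$ be a good coset, witnessed by $y$ and $P_0+\Sigma_0\otimes L_0$. With $P_0$ as origin, its characters $\psi_\Lambda$ are indexed by linear maps $\Lambda:\Sigma_0\to L_U^*$.

At most $|\Sigma|^d$ of these characters are trivial on $\Sigma_0\otimes L_0$. The corresponding Fourier coefficients of $f_{U,y}|_{\mathcal C}$ sum to at least $\alpha$.

Among them, consider those also trivial on the constants $\Sigma_0\otimes1$. Their coefficients sum to the mean of $f_{U,y}$ on a set invariant under adding constants from $\Sigma_0$. Since $T_U(P+c)=T_U(P)+c$, this mean is at most $1/|\Sigma_0|\le\alpha/2$.

So there are $\Lambda$ and $c\in\Sigma_0$ with
$$\Lambda(c)(1)=1,\qquad\mathbb E_{\mathcal C}[f_{U,y}\psi_\Lambda]\ge\rho:=\alpha/(2|\Sigma|^d).$$
The first condition says that $\Lambda(c)$ is evaluation at a point $z\in S_U$. Fix such choices for every good $(U,\mathcal C)$. Define $\Psi(U,P)=f_{U,y}(P)\psi_\Lambda(P)$ on good cosets, and $\Psi=0$ elsewhere. Then
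$$|\Psi|\le1,\qquad\mathbb E\Psi\ge2\kappa,\quad\text{where }\kappa=\eta_1\rho/2\text{ is independent of }k.$$

**Step 4: a strategy for two provers.** Put $\beta=k^{-2/3}$. Obtain $O$ from a uniform $U$ by replacing each equation, independently with probability $\beta$, by the variable in a random position. Let $\pi:S_U\to S_O$ be the projection, and choose $P'\in V\otimes L_O$ uniformly. The queries $(U,P'\circ\pi)$ and $(O,P')$ have the same reduction, so
$$T_U(P'\circ\pi)=T_O(P').\tag{8}$$

For fixed $U$, the map $P'\circ\pi$ is nearly uniform. Its value at a base point is uniform and independent of its $k$ linear parts. Those parts are mutually independent. Each has density $1-\beta+\beta g$ relative to the uniform measure, where $g\le|V|^2$ is a probability density. The $\chi^2$-divergence from uniform is therefore at most $(1+\beta^2|V|^2)^k-1$, which tends to zero. Hence, for large $k$,
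$$\mathbb E\,\Psi(U,P'\circ\pi)\ge\kappa.\tag{9}$$

Let $\bar P:S_O\to V/\Sigma_0$ be $P'$ modulo $\Sigma_0$. The provers act as follows.

- The first receives $(U,\bar P\circ\pi)$, which specifies a coset $\mathcal C$. If it is good, she answers with its point $z$.
- The second receives $(O,\bar P)$, which specifies a coset $\mathcal C'$ of $\Sigma_0\otimes L_O$. He samples $(y',\Lambda')$ with probability equal to the squared Fourier coefficient at $\Lambda'$ of the indicator of $T_O=y'$ on $\mathcal C'$. These probabilities sum to 1 by Parseval. He picks $c'\in\Sigma_0$ uniformly. If $\Lambda'(c')$ is evaluation at a point, he answers with that point.

In all other cases they answer arbitrarily. They win if $\pi$ maps the first answer to the second.

Condition on $U,\pi,\bar P$, and suppose $\mathcal C$ is good. Let $\pi_*:L_U^*\to L_O^*$ be the induced map. By (8), the conditional mean of $\Psi(U,P'\circ\pi)$ is, up to sign, the second prover's coefficient for $(y,\pi_*\Lambda)$. If he samples this pair and picks $c'=c$, he answers $\pi(z)$. By (9) and Cauchy–Schwarz, they win with probability at least $\kappa^2/|\Sigma|$.

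**Step 5: the contradiction.** Call a coordinate *clean* if it was replaced by a variable and $\bar P$ does not depend on it. Coordinates are clean independently, each with probability at least $\beta/|V|$.

Condition on the set of clean coordinates, on the equations and position choices at all other coordinates, and on $\bar P$ as a function of those other coordinates. The clean coordinates still carry independent questions of the equation–variable game. Each prover's input is determined by the conditioning and by that prover's own questions in these coordinates.

The equation–variable game has value at most $11/12$. By parallel repetition, with $n$ clean coordinates the provers win with probability at most $\omega^n$, for an absolute $\omega<1$. Averaging gives
$$\frac{\kappa^2}{|\Sigma|}\le\Big(1-\frac{(1-\omega)\beta}{|V|}\Big)^k.$$
The right side tends to zero because $\beta k\to\infty$. This is a contradiction for large $k$. ∎

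### 5.3 Proof of Theorem 2

Give each plane $S_e$ coordinates by its first two positions, and fix a complement of $\Sigma$ in $V$. A table is freely determined by its values on the reduced queries whose constant term lies in this complement. Take these values, for the two tables separately, as variables. Each outcome of the test is then an equation $x+c=x'+c'$ over $\Sigma$, with $x$ from the first table and $x'$ from the second.

This is a local construction of arity $k$:

- A variable is the tuple of nonblank entries of a question. Its tag records the table, the kinds of entries, and the coefficients of the affine map.
- A constraint is a tuple $U$ together with the seed $(P,a,l)$, written in coordinates.
- The two reductions and the constants $c,c'$ depend only on the seed and the right-hand sides in $U$.

For each constraint introduce a left vertex $y$, with the two edges $y=x+c$ and $y=x'+c'$. This is a unique game on a simple bipartite graph. Its value is $(1+p)/2$, where $p$ is the best acceptance probability of the test.

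Choose $n$ so that $n$-fold repetition takes value $31/32$ down to at most $\delta$. This choice does not depend on the alphabet. Apply Proposition 16 with error $\varepsilon/(2n)$, and put $\xi=\min(1/4,\varepsilon/(2nk))$.

If the 3XOR system has value at least $1-\xi$, the repeated game has value at least $1-\varepsilon$. If the system has value at most $1/2+\xi$, the repeated game has value at most $\delta$. The repeated game is simple and bipartite, has left degree $2^n$, and has translation constraints over $\Sigma^n$.

Regard each left vertex as a constraint whose scope lists its $2^n$ neighbours and whose type lists its translations. In this format the entire reduction is a local construction of arity $nk$. Theorem 14 and Lemma 4 give inseparability. One more fixed interpretation gives the format of [T2], with a binary relation for each permutation. ∎

## 6. The dichotomy

We use Raghavendra's theorem in the explicit form given by its proof, which composes a dictatorship test with a unique game. We may close $\Gamma$ under identification of arguments, since this produces no new instances. We may then assume that every constraint of $J$ has distinct variables.

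**Raghavendra's reduction [Rag].** For every $\Gamma$-instance $J$ and $\eta>0$ there is $\gamma>0$ with the following property. For every finite alphabet $\Sigma$ there is a rational distribution $\mathcal D$ on tuples $(f;z_1,\dots,z_{\mathrm{ar}(f)})$, with $f\in\Gamma$ and $z_j\in D^\Sigma$, for which the next construction works.

Given a left-regular bipartite unique game over $\Sigma$, create a variable $(x,z)$ for each right vertex $x$ and each $z\in D^\Sigma$. Choose a uniform left vertex $y$, a tuple from $\mathcal D$, and independent uniform edges $(y,x_j)$ at $y$. Apply $f$ to the variables $(x_j,z_j\circ\rho_j)$, where $\rho_j$ is the edge's bijection from labels of $x_j$ to labels of $y$. Then:

- if the game has value at least $1-\gamma$, the instance has value at least $\mathrm{sdp}(J)-\eta$;
- if the game has value at most $\gamma$, the instance has value at most $\mathrm{val}(J)+\eta$.

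*Proof of Theorem 1.* For (a), choose $\eta$ with $\mathrm{sdp}(J)-\eta\ge c$ and $\mathrm{val}(J)+\eta\le s$. Apply the reduction to the games of Section 5.3 with $\varepsilon=\delta=\gamma$. With left vertices represented as constraints, it is a local construction of arity one. Its seed consists of the sample from $\mathcal D$ and the positions of the chosen edges. Lemma 4 gives inseparability.

For (b), FPC defines $\mathrm{sdp}(J)$ to within any fixed additive error [DW2, T1]. An instance of value at least $c+\varepsilon$ has $\mathrm{sdp}\ge c+\varepsilon$. By hypothesis, an instance of value less than $s$ has $\mathrm{sdp}\le c$. Approximate the SDP value to within $\varepsilon/3$ and compare it with a rational number strictly between $c+\varepsilon/3$ and $c+2\varepsilon/3$. ∎

**Corollary 17.** No CPT+rk program approximates the value of weighted Max-Cut within a constant factor better than the Goemans–Williamson constant $0.878\ldots$.

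*Proof.* This constant is the integrality ratio of the basic SDP [FS]. Apply Theorem 1(a). ∎

**Corollary 18.** A finite-valued CSP is exactly solvable in CPT+rk if and only if it is exactly solvable in FPC.

*Proof.* By [DW1], if it is not FPC-definable then Max-Cut reduces to it by an FPC interpretation. CPT+rk is closed under these reductions. Apply Corollary 17. ∎
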